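\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\bc}{\boldsymbol c}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\bxi}{\boldsymbol\xi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title{An optimal counting theorem in inverse Littlewood--Offord theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

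\begin{document}
\maketitle

\begin{abstract}
For $\ba\in\F_p^n$, let $\rho(\ba)$ be the largest point probability of
$\pm a_1\pm\dots\pm a_n$, where the signs are independent and uniform.
Ferber, Jain, Luh, and Samotij asked how many vectors satisfy
$\rho(\ba)\ge\rho$, and gave bounds that are effective for
$\rho\ge\exp(-c\sqrt{n\log n})$. We show that for every odd prime
$p\le 2^{(1-\eps)n}$ and every $\rho\in[2/p,1]$ the answer is
\[
 e^{O_\eps(n)}\Big((\rho\sqrt n)^{-n}+p^{\lfloor\log_2(1/\rho)\rfloor}\Big).
\]
This formula is false for $p\ge2^n$. For all the remaining primes we find
the logarithm of the answer up to a factor $1+O(\eps)$. As part of the proof,
we show that a random $n\times n$ sign matrix has corank at least $k$ with
probability $(1/2+o(1))^{kn}$, uniformly in $1\le k<n$. This conjectured
estimate was previously known for $k=o(\sqrt{\log n})$.
\end{abstract}

\section{Introduction}

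\subsection{Littlewood--Offord theory and its inverse}

Let $X=(X_1,\dots,X_n)$ be uniform on $\{\pm1\}^n$. For a vector $\ba$ with
$n$ coordinates in an abelian group, write
\[
 f_{\ba}(x):=\Pr(X\cdot\ba=x),\qquad \rho(\ba):=\max_x f_{\ba}(x).
\]
The classical inequalities of Erd\H os \cite{Erd} and Hal\'asz \cite{Hal}
bound $\rho(\ba)$ when $\ba$ has many nonzero coordinates or few additive
relations. The inverse theorems of Tao and Vu \cite{TV} and of Nguyen and Vu
\cite{NV} start instead from the assumption $\rho(\ba)\ge n^{-O(1)}$, and place
most coordinates of $\ba$ in a small generalized arithmetic progression. One
consequence \cite{NV} is that, for polynomially small $\rho\le n^{-1/2}$, there
are $(\rho\sqrt n)^{-n}n^{o(n)}$ integer vectors with polynomially bounded
entries and $\rho(\ba)\ge\rho$.

\subsection{The counting problem}

Ferber, Jain, Luh, and Samotij \cite{FJLS} observed that counts of this kind
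are what most applications need, and proposed to prove them directly. Their
problem is to estimate
\[
 N_{n,p}(\rho):=\big|\{\ba\in\F_p^n:\rho(\ba)\ge\rho\}\big|.
\]
Their counting theorem \cite[Theorem 1.7]{FJLS} concerns vectors in which every
subvector of length at least $s$ has at least $t$ times the expected number of
vanishing signed sums of $2k$ terms, degenerate sums being excluded by a
parameter $\alpha$. It states that there are at most
$(s/n)^{2k-1}(\alpha t)^{s-n}p^n$ of them. Together with Hal\'asz's inequality,
this gives useful bounds on $N_{n,p}(\rho)$ for
$\rho\ge\exp(-c\sqrt{n\log n})$. These bounds lose a factor $t^s$, and they save
about $\sqrt{s/k}$ per coordinate where one would hope for $\sqrt n$. The
container theorems of Campos, Mattos, Morris, and Morrison \cite{CMMM} and of
Campos, Jenssen, Michelen, and Sahasrabudhe \cite{CJMS} are subject to the same
restriction on $\rho$.

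Exponentially small scales were reached by Tikhomirov \cite{Tik}. He considered
integer vectors in a box whose side is comparable to the reciprocal of the
concentration, and showed that the concentrated ones form a proportion
$e^{-\omega(n)}$ of the box. Hu, Song, and Wu \cite{HSW} recently extended this to
boxes of side $2^nn^{-D}$, for any $D>1$. In these results the ambient set is
tied to the concentration, whereas in the counting problem $p$ may be far larger
than $1/\rho$.

There are two simple ways to achieve $\rho(\ba)\ge\rho$. One may take all
coordinates from an interval of length about $1/(\rho\sqrt n)$, or take
$\lfloor\log_2(1/\rho)\rfloor$ arbitrary coordinates and set the others to zero.
Our main theorem says that these two examples determine the answer.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/10)$ there is a constant $C$ with the following property.
Let $n\ge1$, let $p$ be an odd prime, let $\max\{2/p,2^{-n}\}\le\rho\le1$, and put
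$L=\lfloor\log_2(1/\rho)\rfloor$.
\begin{enumerate}
\item[(i)] If $p\le2^{(1-\eps)n}$, then
\[
 C^{-n}\big((\rho\sqrt n)^{-n}+p^L\big)\le N_{n,p}(\rho)
 \le C^n\big((\rho\sqrt n)^{-n}+p^L\big).
\]
\item[(ii)] If $p>2^{(1-\eps)n}$ and $n\ge C$, then
$p^L\le N_{n,p}(\rho)\le p^{(1+3\eps)L}$.
\end{enumerate}
\end{theorem}

Every vector has $\rho(\ba)\ge\max\{1/p,2^{-n}\}$, so the theorem covers the
whole nontrivial range of $\rho$, up to a factor of two. If
$\rho\le n^{-1/(2\eps)}$, then the first term in (i) dominates, and
$N_{n,p}(\rho)^{1/n}=\Theta_\eps(1/(\rho\sqrt n))$.

\begin{remark}
The estimate in (i) fails for $p\ge2^n$. Take $n$ even and $\rho=2^{-n/2}$. Every
vector whose coordinates split into $n/2$ equal pairs has $\rho(\ba)\ge\rho$, and
there are at least $(cn)^{n/2}p^{n/2}$ such vectors. However,
$(\rho\sqrt n)^{-n}+p^L\le2p^{n/2}$.
\end{remark}

\subsection{The rank of a random sign matrix}

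Let $M_n$ be uniform on $\{\pm1\}^{n\times n}$. If $k<n$, then its first $k+1$ rows
coincide with probability $2^{-kn}$. It has been conjectured that this event gives
the correct rate for $\Pr(\rank M_n\le n-k)$ for all $k$; see \cite{HKSS}, and
also \cite{SW}, where the conjecture is attributed to Vu.

The case $k=1$ is Tikhomirov's theorem \cite{Tik}, which has since been refined to
an asymptotic formula \cite{HSW}. Jain, Sah, and Sawhney \cite{JSS} treated fixed
$k$, and Song and Wang \cite{SW} treated $k=o(\sqrt{\log n})$. The weaker bound
$e^{-ckn}$ was proved by Rudelson \cite{Rud} for $k\le c\sqrt n$, and by Hunter,
Kwan, Sauermann, and Sawhney \cite{HKSS} for all $k$. We prove the conjecture.

\begin{theorem}\label{thm:rank}
For every $\eps>0$, all sufficiently large $n$, and all $1\le k\le n$,
\[
 \Pr(\rank M_n\le n-k)\le2^{-(1-\eps)kn}.
\]
\end{theorem}

This theorem is the first step towards Theorem~\ref{thm:main}. Its sharp exponent
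is what allows $p$ to be as large as $2^{(1-\eps)n}$ in part (i).

\subsection{Further directions and related work}

Part (ii) of Theorem~\ref{thm:main} is less precise than part (i), and we do not
determine $N_{n,p}(\rho)$ up to a factor $C^n$ when $p\ge2^{n-o(n)}$. In particular,
our results do not recover the polynomial precision of \cite{HSW}. It would be
interesting to know whether $\Pr(\rank M_n\le n-k)\le n^{O(n)}2^{-kn}$ for all $k$.

The only deep result that we quote is the Bogolyubov--Ruzsa lemma
(Theorem~\ref{thm:BR}). Ideas borrowed from earlier work are credited where they
are used.

\medskip\noindent\textbf{Organization:}
Section~\ref{sec:elem} contains an elementary counting lemma that is used throughout.
We prove Theorem~\ref{thm:rank} in Section~\ref{sec:rank}. In
Section~\ref{sec:good} we deduce a rough count, and use it to discard vectors
with atypical Fourier transforms. Section~\ref{sec:main} completes the proof of
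Theorem~\ref{thm:main}.

\medskip\noindent\textbf{Notation:}
Logarithms are to base $2$ unless another base is shown. Ranks are over $\Q$ unless
another field is named. We write $\Z_q=\Z/q\Z$, $e_q(x)=\exp(2\pi ix/q)$, and
$(g*f)(x)=\sum_yg(y)f(x-y)$. We often use that deleting coordinates of $\ba$ cannot
decrease $\rho(\ba)$.

\section{An elementary counting lemma}\label{sec:elem}

The following lemma bounds the number of ways to extend a vector while keeping a large
atom. Each new coordinate costs $O(1/\rho)$, and each halving of the atom costs one
free group element. The backward path in the proof is modelled on the descendant
sequences of \cite{Tik}.

\begin{lemma}\label{lem:ext}
Let $G$ be an abelian group of odd order $|G|\ge3$ and let $\rho>0$. Suppose that
$g\colon G\to[0,\infty)$ satisfies $\sum_xg(x)\le\mu$ and $\max g\le2^h\rho$. Put
$\mathcal B=\{\bb\in G^m:\max(g*f_{\bb})\ge\rho\}$.
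\begin{enumerate}
\item[(a)] We have $|\mathcal B|\le|\supp g|\,(6\mu/\rho)^m|G|^h$.
\item[(b)] Suppose that $\sum_xg(x)=1$ and $K\ge1$. Assign to every sequence of fewer
than $m$ elements of $G$ a set $S(\cdot)\subseteq G$ of size at most $1/(K\rho)$. Then
at most $K^{-m'}|\supp g|\,(6/\rho)^m|G|^h$ vectors $\bb\in\mathcal B$ satisfy
$b_i\in S(b_1,\dots,b_{i-1})$ for at least $m'$ indices $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\mathcal B\neq\emptyset$ and, after rescaling $g$ and $\rho$, that
$\sum_xg(x)=\mu=1$. Then $\rho\le1$, and (a) is the case $m'=0$ of (b).

Fix $\bb\in\mathcal B$ and let $g_i=g*f_{(b_1,\dots,b_i)}$. Choose $x_m$ with
$g_m(x_m)\ge\rho$. Given $x_i$, choose a sign $\sigma_i$ that maximizes
$g_{i-1}(x_i-\sigma_ib_i)$, and put $x_{i-1}=x_i-\sigma_ib_i$. Then
\[
 g_i(x_i)=\frac{1+\theta_i}2\,g_{i-1}(x_{i-1}),\quad\text{where}\quad
 \theta_i=\frac{g_{i-1}(x_{i-1}+2\sigma_ib_i)}{g_{i-1}(x_{i-1})}\in[0,1].
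\]
Hence $g_i(x_i)\ge\rho$ for all $i$, and the numbers $h_i=\log(2/(1+\theta_i))\ge0$
sum to at most $h$. Since $\theta\mapsto(1+\theta)^{\log|G|}$ is convex,
\begin{equation}\label{eq:convex}
 |G|^{-h_i}=\frac{(1+\theta_i)^{\log|G|}}{|G|}\le\frac1{|G|}+\theta_i.
\end{equation}

Now generate a vector at random, working forwards. Choose $x_0\in\supp g$ and
$\sigma\in\{\pm1\}^m$ uniformly. At step $i$, use one of the following rules, each
with probability $1/3$, and then put $x_i=x_{i-1}+\sigma_ib_i$:
\begin{itemize}
\item choose $b_i$ uniformly from $G$;
\item sample $y$ from $g_{i-1}$ and solve $x_{i-1}+2\sigma_ib_i=y$ for $b_i$;
\item choose $b_i$ uniformly from $S(b_1,\dots,b_{i-1})$, or put $b_i=0$ if this set
is empty.
\end{itemize}
Suppose that all choices before step $i$ agree with our fixed vector and its path. By
\eqref{eq:convex}, the correct $b_i$ is produced with probability at least
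$\frac13(|G|^{-1}+\theta_i\rho)\ge\frac\rho3|G|^{-h_i}$. If
$b_i\in S(b_1,\dots,b_{i-1})$, this probability is at least $K\rho/3$. So every vector
counted in (b) is produced with probability at least
$K^{m'}|\supp g|^{-1}(\rho/6)^m|G|^{-h}$. These probabilities sum to at most one.
\end{proof}

We also need two standard facts. The first is Odlyzko's observation \cite{Odl} that,
over a field of characteristic other than $2$, an affine subspace of dimension $r$
contains at most $2^r$ sign vectors. Indeed, its points are determined by some $r$
coordinates. The second is an inequality of Hal\'asz type.

\begin{lemma}\label{lem:bases}
Let $q$ be odd. If the coordinates of $\ba\in(\Z_q^j)^n$ include $J\ge1$ disjoint
bases of $\Z_q^j$, then $\rho(\ba)\le(1/q+J^{-1/2})^j$.
\end{lemma}

\begin{proof}
Let $I_1,\dots,I_J$ index the bases. By Fourier inversion and H\"older's inequality,
\[
 \rho(\ba)\le\E_{\xi\in\Z_q^j}\prod_{l=1}^J\prod_{i\in I_l}|\cos(2\pi\xi\cdot a_i/q)|
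 \le\big(\E_{y\in\Z_q}|\cos(2\pi y/q)|^J\big)^j.
\]
As $q$ is odd, the last expectation equals $q^{-1}\sum_{|z|<q/2}\cos^J(\pi z/q)$. This
is at most $1/q+\int_{\mathbb R}e^{-J\pi^2t^2/2}\,dt\le1/q+J^{-1/2}$.
\end{proof}

\section{The rank of a random sign matrix: proof of Theorem~\ref{thm:rank}}
\label{sec:rank}

\subsection{Overview of the proof}

When the corank is linear in $n$, we work modulo a large fixed prime and fix a maximal
invertible submatrix. Each entry outside its rows and columns is then a bilinear
function of two sign vectors of length $r$, where $r$ is the rank. We show that such a
function can often equal $\pm1$ on $U\times V$ only if $|U||V|$ is not much larger
than $2^r$.

When the corank $k$ is small, we use the surjection $\Z^n\to\Z^k$ that kills the rows.
We pass to larger and larger quotients of $\Z^k$, of order a power of $3$, until the
image of $X$ begins to fail to equidistribute. It then fails in many independent
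directions at once, and a moment computation shows that this is very rare.

\subsection{Large corank}

Fix a prime $q\ge5$. For a nonempty set $U\subseteq\{\pm1\}^r\subseteq\F_q^r$, let
$\widehat\mu_U(\xi)=\E_{u\in U}e_q(\xi\cdot u)$. The next lemma is proved by the usual
tensorization of a two-point inequality; see \cite{DGIM} for related energy bounds over
the integers.

\begin{lemma}\label{lem:HY}
There is an even integer $s=s(q)$ such that, for all $r$ and $U$ as above,
\[
 \E_{\xi\in\F_q^r}|\widehat\mu_U(\xi)|^s\le2^r|U|^{-\log q}.
\]
\end{lemma}

\begin{proof}
Let $H$ be the binary entropy function, and choose $\delta\in(0,1/2)$ with
$q^{H(\delta)}\le2$. For $x\in[0,1]$, put
\[
 \Phi_s(x)=\E_{y\in\F_q}|xe_q(y)+(1-x)e_q(-y)|^s.
\]
As $s\to\infty$, this tends to $1/q$ uniformly on $[\delta,1-\delta]$. Fix an even
$s\ge2\log q$ with $\Phi_s\le2/q$ on that interval. Since $\Phi_s\le1$ everywhere, we
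have $\Phi_s(x)\le2q^{-H(x)}$ for all $x\in[0,1]$.

Define $\gamma\in(1,2]$ by $1/\gamma=1-(\log q)/s$. Jensen's inequality gives
$x^\gamma+(1-x)^\gamma\ge2^{-(\gamma-1)H(x)}$, and so
$\Phi_s(x)\le2(x^\gamma+(1-x)^\gamma)^{s/\gamma}$. We claim that every
$F\colon\{\pm1\}^r\to\mathbb C$ satisfies
\begin{equation}\label{eq:HY}
 \E_\xi|\widehat F(\xi)|^s\le2^r\Big(\sum_u|F(u)|^\gamma\Big)^{s/\gamma},
 \qquad\text{where }\widehat F(\xi)=\sum_uF(u)e_q(\xi\cdot u).
\end{equation}
We have just proved this for $r=1$ and $F\ge0$. As $s$ is even, expanding the left side
shows that it does not decrease when $F$ is replaced by $|F|$. This settles the case
$r=1$. For $r>1$, let $F_\pm$ be the restrictions of $F$ to $u_r=\pm1$. The case $r=1$
and the triangle inequality in $L^{s/\gamma}$ give
\[
 \E|\widehat F|^s\le2\,\E\big(|\widehat F_+|^\gamma+|\widehat F_-|^\gamma\big)^{s/\gamma}
 \le2\big((\E|\widehat F_+|^s)^{\gamma/s}+(\E|\widehat F_-|^s)^{\gamma/s}\big)^{s/\gamma},
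\]
and \eqref{eq:HY} follows by induction. Finally, take $F=1_U/|U|$.
\end{proof}

The following consequence may be viewed as a robust relative of the theorem of Kupavskii
and Weltge on binary scalar products \cite{KW}. The double application of H\"older's
inequality is familiar from bilinear exponential sums, as in \cite{Bou}.

\begin{lemma}\label{lem:bilinear}
Let $Q$ be an invertible $r\times r$ matrix over $\F_q$ and let
$U,V\subseteq\{\pm1\}^r$. If $u^TQv\in\{\pm1\}$ for at least $4|U||V|/q$ pairs
$(u,v)\in U\times V$, then
\[
 |U||V|\le\Lambda:=2^{r+2r/\log q+s^2}.
\]
\end{lemma}

\begin{proof}
Assume that $U$ and $V$ are nonempty. The form $u^TQv$ takes some value with probability
at least $2/q$. So there is a $\lambda\ne0$ with
$\beta:=|\E_{u,v}e_q(\lambda u^TQv)|\ge1/q$. Let $y=v_1-v_2+\dots+v_{s-1}-v_s$, where the
$v_i$ are independent and uniform in $V$. Then
\[
 \beta^s\le\E_u|\E_ve_q(\lambda u^TQv)|^s=\E_y\,\widehat\mu_U(\lambda Qy).
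\]
By Fourier inversion, every atom of $y$ has probability at most
$\E_\xi|\widehat\mu_V(\xi)|^s$. Since $\lambda Q$ is invertible, Lemma~\ref{lem:HY} gives
\[
 q^{-s^2}\le\E_y|\widehat\mu_U(\lambda Qy)|^s
 \le q^r\,\E_\xi|\widehat\mu_U(\xi)|^s\,\E_\xi|\widehat\mu_V(\xi)|^s
 \le(4q)^r(|U||V|)^{-\log q}.
\]
The lemma follows on taking logarithms.
\end{proof}

\begin{proposition}\label{prop:large}
For every $\eta>0$, all sufficiently large $n$, and all $r\le n$, at most
$2^{rn+\eta n^2}$ matrices in $\{\pm1\}^{n\times n}$ have rank at most $r$.
\end{proposition}

\begin{proof}
Reduction modulo $q$ does not increase the rank, so it suffices to bound the number of
matrices of rank exactly $r\ge1$ over $\F_q$. Put $k=n-r$. There are at most $4^n2^{r^2}$
choices for the position and the entries of an invertible $r\times r$ submatrix. Let $Q$
be its inverse. Let $u_1,\dots,u_k\in\{\pm1\}^r$ be the other rows, restricted to its
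columns, and let $v_1,\dots,v_k$ be the other columns, restricted to its rows. The
remaining entries are $u_i^TQv_j$, and they must all equal $\pm1$.

For $0\le i\le k$, let $V_i$ be the set of $v\in\{\pm1\}^r$ with $u_l^TQv\in\{\pm1\}$
for all $l\le i$. The number of ways to complete the matrix is
\begin{equation}\label{eq:completions}
 \sum_{u_1,\dots,u_k}|V_k|^k\le
 \sum_{\substack{u_1,\dots,u_k\\V_k\ne\emptyset}}\ \prod_{i=1}^k|V_{i-1}|.
\end{equation}
Call step $i$ \emph{light} if $|V_i|<4|V_{i-1}|/q$. If $V_k\ne\emptyset$, then at most
$r/\log(q/4)$ steps are light. Given $u_1,\dots,u_{i-1}$, Lemma~\ref{lem:bilinear} shows
that at most $\Lambda/|V_{i-1}|$ choices of $u_i$ give a step that is not light.

Fix the set of light steps, and sum over $u_k,u_{k-1},\dots,u_1$ in turn. A light step
contributes a factor of at most $4^r$, and any other step a factor of at most $\Lambda$.
Hence \eqref{eq:completions} is at most $2^k\Lambda^k4^{r^2/\log(q/4)}$. The logarithm of
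the number of matrices is therefore at most
\[
 r^2+rk+4n^2/\log(q/4)+O_q(n).
\]
Since $r^2+rk=rn$, it remains to take $q$ large in terms of $\eta$.
\end{proof}

\subsection{Small corank}

\begin{proposition}\label{prop:small}
For every $\eps\in(0,1/10)$ there is a $\delta>0$ such that, for all sufficiently large
$n$ and all $1\le k\le\delta n$,
\[
 \Pr(\rank M_n=n-k)\le2^{-(1-2\eps)kn}.
\]
\end{proposition}

The proof is a $3$-adic, multidimensional version of Tikhomirov's threshold argument
\cite{Tik}. Union bounds over finite quotients of the cokernel appear in work of Nguyen
and Wood \cite{NW}. Expanding a Fourier moment and counting relations among the
frequencies is the method of \cite{HSW}, where it is applied to a single normal vector.

\begin{proof}
Let $q$ now be a power of $3$ with $\log(q/2)\ge100/\eps^2$, and set
\[
 J=2q^2,\qquad\delta=\eps/(4J),\qquad j=\lceil\eps k\rceil.
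\]
We first discard two events; the first is handled as in \cite{KKS}.

Let $\mathcal E_1$ be the event that $M_n$ has rank $n-k$ and its row space contains at most
$2^{\eps n}$ sign vectors. Choosing $n-k$ rows that span this space, and exposing them
first, we see that $\Pr(\mathcal E_1)\le n^k2^{-(1-\eps)kn}$.

Let $\mathcal E_2$ be the event that some $Jk$ columns have rank at most $Jk-(k-j+1)$ over
$\F_3$. In this case some $k-j+1\ge(1-\eps)k$ of these columns lie in the span of the rest
of them. By Odlyzko's observation,
\[
 \Pr(\mathcal E_2)\le(2n)^{Jk}2^{-(n-Jk)(1-\eps)k}\le(2n)^{Jk}2^{-(1-5\eps/4)kn}.
\]

Suppose now that $M_n$ has rank $n-k$ and that neither event occurs. Let $R$ be the
rational row space. Since $\Z^n/(R\cap\Z^n)\cong\Z^k$, there is a vector $\bw\in(\Z^k)^n$,
whose coordinates generate $\Z^k$, such that an integer vector $x$ lies in $R$ if and only
if $x\cdot\bw=0$. In particular, $f_{\bw}(0)>2^{-(1-\eps)n}$.

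\begin{claim}
There is a homomorphism $\psi\colon\Z^k\to\Z_q^j$ such that $\psi(w_1),\dots,\psi(w_n)$
include $J$ disjoint bases.
\end{claim}

\begin{proof}
Reduce the $w_i$ modulo $3$. Choose disjoint index sets $I_1,\dots,I_J$ in turn, each
indexing a basis for the span of the vectors not chosen earlier. Let $W\subseteq\F_3^k$ be
the span of the vectors that remain at the end.

Each functional $\ell$ that vanishes on $W$ gives a null vector $(\ell(w_i))_{i\le n}$ of
$M_n$ over $\F_3$, supported on $I_1\cup\dots\cup I_J$. Distinct functionals give distinct
null vectors. As $\mathcal E_2$ does not occur, $\dim W\ge j$. So some linear map
$\F_3^k\to\F_3^j$ is surjective on $W$. The vectors indexed by any $I_l$ span a space
containing $W$, so their images include a basis. Lift this map to an integer matrix and
reduce modulo $q$. A square matrix that is invertible modulo $3$ is invertible modulo $q$,
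which proves the claim.
\end{proof}

For a subgroup $\Gamma\le\Z^k$ of finite index, let
$t(\Gamma)=[\Z^k:\Gamma]\Pr(X\cdot\bw\in\Gamma)$. Call $\Gamma$ \emph{admissible} if it is
contained in $\ker\psi$, its index $D$ is a power of $3$, and
\[
 t(\Gamma)\le2^j+\frac{\log_3D}n.
\]
By Lemma~\ref{lem:bases}, $\ker\psi$ is admissible. Since $t(\Gamma)\ge D2^{-(1-\eps)n}$
and $n$ is large, every admissible subgroup has $D<3^n$. It therefore satisfies
\begin{equation}\label{eq:adm}
 t(\Gamma)\le2^j+1\le3^k\qquad\text{and}\qquad D\le3^k2^{(1-\eps)n}.
\end{equation}

Fix an admissible $\Gamma$ of largest index. After a change of basis of $\Z^k$, we have
$\Gamma=d_1\Z\times\dots\times d_k\Z$, where $d_1\ge\dots\ge d_k$ are powers of $3$. As
$\Z^k/\Gamma$ maps onto $\Z_q^j$, we have $q\mid d_j$. Put
\[
 G=\Z^k/3\Gamma=\Z_{3d_1}\times\dots\times\Z_{3d_k},
 \qquad\text{so that}\qquad |G|=3^kD\le2^{(1-\eps/2)n}.
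\]
The characters of $G$ are $\chi_\xi(y)=\prod_ie_{3d_i}(\xi_iy_i)$, for $\xi\in G$. For
$i\le j$, let $\Xi_i$ be the set of $\xi$ whose $i$th coordinate is the only one not
divisible by $3$. For $\ba\in G^n$, define the real number
\[
 F_i(\ba)=\sum_{\xi\in\Xi_i}\E_X\,\chi_\xi(X\cdot\ba).
\]

Let $\ba$ be the image of $\bw$ in $G^n$, and let $\Gamma_i$ be obtained from $\Gamma$ by
replacing $d_i$ with $3d_i$. By orthogonality, $t(\Gamma)$ is the sum of
$\E_X\chi_\xi(X\cdot\ba)$ over the characters that are trivial on $\Gamma$, and likewise
for $\Gamma_i$. Hence $F_i(\ba)=t(\Gamma_i)-t(\Gamma)$. Since $\Gamma_i$ is not admissible,
and by \eqref{eq:adm},
\begin{equation}\label{eq:witness}
 F_i(\ba)>1/n\quad\text{for all }i\le j,\qquad\text{and}\qquad
 f_{\ba}(0)\le t(\Gamma)/D\le9^k/|G|.
\end{equation}
Moreover, every row $x$ of $M_n$ satisfies $x\cdot\ba=0$.

We take a union bound over the at most $n^k$ possible groups $G$, and over all $\ba\in G^n$
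satisfying \eqref{eq:witness}. As $J$ is even, Markov's inequality bounds the probability of
the present case by
\begin{equation}\label{eq:union}
 n^k\,9^{kn}\,n^{jJ}\max_G\ \E_{\ba\in G^n}\prod_{i=1}^jF_i(\ba)^J.
\end{equation}
Put $m=jJ\le\eps n/4$. Expanding the product, and averaging over the $n$ independent uniform
coordinates of $\ba$, gives
\[
 \E_{\ba\in G^n}\prod_{i=1}^jF_i(\ba)^J
 =\sum_{\bxi\in\Xi_1^J\times\dots\times\Xi_j^J}f_{\bxi}(0)^n,
\]
where $\bxi$ is regarded as a vector in $G^m$.

Reduce the first $j$ coordinates of $G$ modulo $q$. Under this homomorphism, any choice of
one element from each $\Xi_i$ becomes a basis of $\Z_q^j$, because the resulting matrix is
diagonal and invertible modulo $3$. By Lemma~\ref{lem:bases}, every $\bxi$ in the sum
satisfies $f_{\bxi}(0)\le(2/q)^j\le2^{-h_0}$, where $h_0=\lceil99k/\eps\rceil$. By
Lemma~\ref{lem:ext}(a), with $g$ the point mass at $0$, at most
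$(12\cdot2^h)^m|G|^{h+1}$ vectors $\bxi$ satisfy $2^{-h-1}<f_{\bxi}(0)\le2^{-h}$. The sum is
therefore at most
\[
 \sum_{h\ge h_0}(12\cdot2^h)^m|G|^{h+1}2^{-hn}
 \le12^m2^n\sum_{h\ge h_0}2^{-\eps hn/4}\le2^{-20kn}.
\]
So \eqref{eq:union} is at most $2^{-kn}$ for large $n$. Adding the probabilities of
$\mathcal E_1$ and $\mathcal E_2$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rank}}

We may assume that $\eps<1/10$. Take $\delta$ from Proposition~\ref{prop:small}, and apply
Proposition~\ref{prop:large} with $\eta=\eps\delta$ when $k>\delta n$. This gives
$\Pr(\rank M_n=n-k)\le2^{-(1-2\eps)kn}$ for every $k\ge1$. The theorem follows by summing a
geometric series and rescaling $\eps$.\qed

\section{`Good' and `bad' vectors}\label{sec:good}

From here until the end of Section~\ref{sec:stable}, we fix $\eps\in(0,1/10)$ and assume that
\[
 n\text{ is sufficiently large},\qquad p\le2^{(1-\eps)n},\qquad 2/p\le\rho\le1.
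\]
The positive constants $c,C$ and all implicit constants depend only on $\eps$, and may change
from line to line.

\subsection{A rough count}

\begin{lemma}\label{lem:rough}
We have $N_{n,p}(\rho)\le(n/\rho)^n$.
\end{lemma}

\begin{proof}
Let $\kappa$ and $\kappa_p$ be the coranks of $M_n$ over $\Q$ and over $\F_p$. A nonzero minor
of order $n-\kappa$ is divisible by $p^{\kappa_p-\kappa}$, as one sees from the Smith normal
form. So $p^{\kappa_p}\le n^{n/2}p^\kappa$ by Hadamard's inequality. Theorem~\ref{thm:rank},
applied with $\eps/2$, gives $\E p^\kappa\le\sum_{k\ge0}2^{-\eps kn/2}\le2$. Hence
\[
 \sum_{\ba\in\F_p^n}\rho(\ba)^n\le\sum_{x\in\F_p}\sum_{\ba\in\F_p^n}
 \Pr\big(M_n\ba=(x,\dots,x)^T\big)\le p\,\E p^{\kappa_p}\le2pn^{n/2}\le n^n.\qedhere
\]
\end{proof}

This is within a factor $n^{O(n)}$ of the truth. We may therefore discard any class of vectors
for which we can save a large power of $n$ on each of $\Omega(n)$ coordinates.

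\subsection{Level sets}

For a vector $\ba$ over $\F_p$ of any length, put
\[
 \varphi_{\ba}(\xi)=\prod_i\cos(2\pi\xi a_i/p),\qquad
 T_u(\ba)=\Big\{\xi\in\F_p:\sum_i\sin^2(2\pi\xi a_i/p)\le u\Big\}.
\]
Thus $\varphi_{\ba}$ is the Fourier transform of $f_{\ba}$, and
$|\varphi_{\ba}(\xi)|\le e^{-u/2}$ for $\xi\notin T_u(\ba)$.

\begin{definition}
Let $B=100/\eps$. A vector $\ba\in\F_p^n$ with $\rho(\ba)\ge\rho$ is \emph{good} if
\begin{enumerate}
\item[(G1)] $|T_{\sqrt n}(\ba)|\le n^B\rho p$, and
\item[(G2)] $\sum_{\xi\in T_{n^{1/4}}(\ba)\setminus\{0\}}|\varphi_{\ba}(\xi)|\ge\rho p/4$.
\end{enumerate}
Otherwise it is \emph{bad}.
\end{definition}

The point is that the concentration of a good vector comes from level sets of low height,
even when $\rho$ is exponentially small. To count the vectors that fail (G1), we show that a
large level set leaves few choices for the next coordinate. For a nonempty $T\subseteq\F_p$,
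let $T^*$ be the set of $x\in\F_p$ such that $\sin^2(2\pi\xi x/p)\le n^{-1/3}$ for at least
$n^{-1/10}|T|$ elements $\xi\in T$.

\begin{lemma}\label{lem:predict}
If $p>n$, then $|T^*|\le np/|T|$.
\end{lemma}

\begin{proof}
Let $\beta=\lfloor n^{1/3}\rfloor$ and write
$\cos^{2\beta}(2\pi y/p)=\sum_{|l|\le\beta}c_le_p(2ly)$. The coefficients $c_l$ are nonnegative,
they sum to $1$, and $c_0\le\beta^{-1/2}$. For $x\in T^*$ we have
$\E_{\xi\in T}\cos^{2\beta}(2\pi\xi x/p)\ge n^{-1/10}/4$, and so
\[
 \Big|\sum_{l\ne0}c_l\,\E_{\xi\in T}\,e_p(2l\xi x)\Big|\ge n^{-1/10}/8.
\]
By Parseval's identity and the triangle inequality, the left side has $\ell^2$-norm at most
$(p/|T|)^{1/2}$ as a function of $x\in\F_p$. Hence $|T^*|\le64n^{1/5}p/|T|$.
\end{proof}

\subsection{Eliminating bad vectors}

\begin{proposition}\label{prop:bad}
There are at most $(n\rho)^{-n}$ bad vectors.
\end{proposition}

\begin{proof}
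Write a vector with $\rho(\ba)\ge\rho$ as $\ba=(\ba',\bb,\bc)$, where $\bb$ and $\bc$ have length
$m=\lfloor\eps n/4\rfloor$ and $\ba'$ has length $n'=n-2m$. Then $p\le2^{n'-\eps n/2}$, so
Lemma~\ref{lem:rough} applies, with $\eps/2$, in dimensions $n'$ and $n'+m$. Let $d\ge0$ be the
integer with $2^d\rho\le\rho(\ba')<2^{d+1}\rho$. We count $\ba'$ by Lemma~\ref{lem:rough}, and then
$(\bb,\bc)$ by Lemma~\ref{lem:ext}(a) with $g=f_{\ba'}$. The number of $\ba$ with a given $d$ is
thus at most
\begin{equation}\label{eq:givend}
 \Big(\frac n{2^d\rho}\Big)^{n'}\Big(\frac6\rho\Big)^{2m}p^{d+2}
 \le n^{2n}\rho^{-n}2^{-\eps dn/2}.
\end{equation}
We remove three classes of vectors, each of size at most $n^{-2n}\rho^{-n}$, and then show that
all other vectors are good.

\medskip\noindent\emph{Class 1: $\rho(\ba')>n^B\rho$.}
Here $d\ge B\log n-1$, and the required bound follows by summing \eqref{eq:givend}.

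\medskip\noindent\emph{Class 2: $|T_{\sqrt n}(\bb)|>n^B\rho p$.}
If this class is nonempty, then $p>n$. As in \cite{FJLS}, we reorder the coordinates of $\bb$,
starting from the end. The set $T^{(i)}=T_{\sqrt n}(b_1,\dots,b_i)$ does not depend on the order of
$b_1,\dots,b_i$. So for $i=m,m-1,\dots,1$ we may, by averaging, choose which of these coordinates
comes last so that
\[
 \E_{\xi\in T^{(i)}}\sin^2(2\pi\xi b_i/p)\le\sqrt n/i.
\]
For $i>m/2$, Markov's inequality shows that at least half of the elements $\xi\in T^{(i)}$ satisfy
$\sin^2(2\pi\xi b_i/p)\le n^{-1/3}$.

The sets $T^{(i)}$ are nonempty and decreasing, and $p\le2^n$. Hence
$|T^{(i)}|\ge2n^{-1/10}|T^{(i-1)}|$ for all but $O(n/\log n)$ indices. It follows that
$b_i\in(T^{(i-1)})^*$ for at least $m/4$ indices $i$. This set is determined by
$b_1,\dots,b_{i-1}$, and it has size at most $n^{1-B}/\rho$ by Lemma~\ref{lem:predict}.

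We may therefore use Lemma~\ref{lem:ext}(b) in place of (a) in \eqref{eq:givend}, with $K=n^{B-1}$
and $m'=m/4$. Here a prefix with level set $T=T_{\sqrt n}(\cdot)$ is assigned $T^*$ if
$|T|>n^B\rho p$, and the empty set otherwise. Summing over $d$ and over the orderings of $\bb$, we
find that the class has size at most
\[
 2\,m!\,n^{2n}\rho^{-n}n^{-(B-1)m/4}\le n^{-2n}\rho^{-n}.
\]

\medskip
For a vector outside the first two classes, write $f_{(\ba',\bb)}=g_1+g_2$, where
\[
 g_1(x)=\frac1p\sum_{\xi\in T_{\sqrt n}(\bb)}\varphi_{\ba'}(\xi)\varphi_{\bb}(\xi)e_p(-\xi x).
\]
Both $f_{(\ba',\bb)}$ and $|g_1|$ are bounded by $n^B\rho$. Together with Parseval's identity, this
gives
\[
 \max|g_2|\le2n^B\rho,\qquad
 \sum_x|g_2(x)|^2\le e^{-\sqrt n}\sum_xf_{\ba'}(x)^2\le e^{-\sqrt n}n^B\rho.
\]
The last block $\bc$ will turn this $\ell^2$ bound into a pointwise one; a similar removal of spikes
occurs in \cite{Tik}.

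\medskip\noindent\emph{Class 3: the remaining vectors with $\max(|g_2|*f_{\bc})>\rho/8$.}
By Lemma~\ref{lem:rough}, there are at most $(n/\rho)^{n-m}$ choices of $(\ba',\bb)$. Fix one. Let
$g$ equal $|g_2|$ where $|g_2|\ge\rho/16$, and zero elsewhere. Then
\[
 \sum_xg(x)\le\mu:=16n^Be^{-\sqrt n}\qquad\text{and}\qquad\max(g*f_{\bc})\ge\rho/16.
\]
By Lemma~\ref{lem:ext}(a), there are at most $(96\mu/\rho)^mp^{1+\log(32n^B)}$ choices of $\bc$. So the
class has size at most $n^{O(n)}e^{-m\sqrt n}\rho^{-n}\le n^{-2n}\rho^{-n}$.

\medskip
Now suppose that $\ba$ lies in none of the classes. Then (G1) holds, because
$T_{\sqrt n}(\ba)\subseteq T_{\sqrt n}(\bb)$. Moreover,
\[
 \rho\le\max|g_1*f_{\bc}|+\frac\rho8
 \le\frac1p\sum_{\xi\in T_{\sqrt n}(\bb)}|\varphi_{\ba}(\xi)|+\frac\rho8.
\]
The frequency $\xi=0$ contributes $1/p\le\rho/2$ to the right side. The frequencies outside
$T_{n^{1/4}}(\ba)$ contribute at most $n^B\rho\exp(-n^{1/4}/2)\le\rho/8$. The other frequencies must
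contribute at least $\rho/4$, which is (G2).
\end{proof}

\section{Proof of the counting theorem}\label{sec:main}

\subsection{Overview of the proof}

The level sets of a good vector grow only polynomially between heights $n^{1/4}$ and $\sqrt n$, so one
of them has bounded doubling. A slightly higher level set then contains a large generalized arithmetic
progression of bounded rank. There are only $p^{O(1)}=e^{O(n)}$ such progressions, and each confines
nearly all coordinates of $\ba$ to a small set. This use of level sets and of a Freiman-type theorem
follows Hal\'asz \cite{Hal} and Nguyen and Vu \cite{NV}. Proposition~\ref{prop:bad} is what makes it
available when $\rho$ is not polynomially large. The few remaining coordinates are counted by
Lemma~\ref{lem:ext}, and they give rise to the term $p^L$.

\subsection{Progressions in level sets}

A \emph{GAP of rank $r$} in $\F_p$ is a set of the form
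$\{x_0+l_1x_1+\dots+l_rx_r:0\le l_i<N_i\}$ with $1\le N_i\le p$. There are at most $p^{2r+1}$ GAPs of
rank at most $r$. We use the Bogolyubov--Ruzsa lemma, due in general abelian groups to Green and Ruzsa
\cite{GR}. The following statement is a special case of \cite[Theorem 1.1]{San}, since every coset
progression in $\F_p$ is a GAP.

\begin{theorem}\label{thm:BR}
If $A\subseteq\F_p$ is nonempty and $|A+A|\le K|A|$, then $A+A-A-A$ contains a GAP of rank $O_K(1)$
and size $\Omega_K(|A|)$.
\end{theorem}

We also recall Hal\'asz's growth estimate. Let $\Psi(x)$ be a nonnegative linear combination of
functions $\sin^2(2\pi xy/p)$, and let $S_u=\{x\in\F_p:\Psi(x)\le u\}$. The function $\sqrt\Psi$ is even
and subadditive, so the $l$-fold sumset of $S_u$ lies in $S_{l^2u}$. Taking
$l=\lfloor\sqrt{v/u}\rfloor$ in the Cauchy--Davenport theorem gives
\begin{equation}\label{eq:CD}
 |S_v|\ge\min\Big\{p,\ \tfrac12\sqrt{v/u}\,(|S_u|-1)\Big\}\qquad(0<u\le v).
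\end{equation}

\begin{lemma}\label{lem:GAP}
For every good $\ba$, there are an integer $v\in[n^{1/4},\sqrt n]$ and a GAP $P\subseteq T_{16v}(\ba)$
of rank $O(1)$ with $|P|\ge cp\min\{1,\rho\sqrt v\}$.
\end{lemma}

\begin{proof}
Write $T_u=T_u(\ba)$ and $v_0=\lceil n^{1/4}\rceil$. By (G2),
\[
 \rho p/4\le\sum_{u=1}^{v_0}e^{-(u-1)/2}(|T_u|-1).
\]
Since $\sum_u\sqrt u\,e^{-(u-1)/2}$ converges, some $u\le v_0$ satisfies $|T_u|-1\ge c\sqrt u\,\rho p$.
By \eqref{eq:CD},
\[
 |T_v|\ge cp\min\{1,\rho\sqrt v\}\ge c\rho p\qquad\text{for all }v\ge v_0.
\]
Consider the $\Omega(\log n)$ numbers $v=4^iv_0$ with $i\ge0$ and $4v\le\sqrt n$. By (G1), the product of
the corresponding ratios $|T_{4v}|/|T_v|$ is $O(n^B)$. So one of these numbers satisfies
$|T_v+T_v|\le|T_{4v}|\le C|T_v|$. Apply Theorem~\ref{thm:BR} to $T_v$, noting that
$T_v+T_v-T_v-T_v\subseteq T_{16v}$.
\end{proof}

\subsection{Counting stable vectors}\label{sec:stable}

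\begin{definition}
A vector $\ba$ of length $n$ is \emph{stable} if $\rho(\ba')\le2\rho(\ba)$ whenever $\ba'$ is obtained
from $\ba$ by deleting at most $n^{2/3}$ coordinates.
\end{definition}

\begin{proposition}\label{prop:stable}
Let $R=1+1/(\rho\sqrt n)$. At most $(CR)^n$ stable vectors $\ba\in\F_p^n$ satisfy
$\rho\le\rho(\ba)<2\rho$.
\end{proposition}

\begin{proof}
We may assume that $p$ exceeds a large constant, as otherwise the bound $p^n$ suffices. By
Proposition~\ref{prop:bad}, we need only count good vectors. There are at most $np^{O(1)}\le C^n$
possibilities for the pair $(v,P)$ in Lemma~\ref{lem:GAP}. Fix one of them, and note that
$|P|\ge c\min\{p,\sqrt v\}\ge5$. Put
\[
 \Psi(x)=\E_{\xi\in P}\sin^2(2\pi\xi x/p),\qquad S_u=\{x\in\F_p:\Psi(x)\le u\}.
\]
Parseval's identity gives $\sum_x(1-2\Psi(x))^2\le p/|P|$, so $|S_{1/4}|\le4p/|P|<p$. Hence, by
\eqref{eq:CD},
\begin{equation}\label{eq:dual}
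 |S_u|\le1+16\sqrt u\,p/|P|\qquad(0<u\le1/4).
\end{equation}

Since $P\subseteq T_{16v}(\ba)$, we have $\sum_i\Psi(a_i)\le16v$. Thus the set
$E=\{i:\Psi(a_i)>1/4\}$ has at most $64\sqrt n$ elements, and the positive integers
$y_i=\lfloor n\Psi(a_i)/v\rfloor+1$ sum to at most $17n$. Fix $E$ and $(y_i)_{i\le n}$, in at most
$2^{18n}$ ways. For $i\notin E$, apply \eqref{eq:dual} with $u=\min\{1/4,y_iv/n\}$. The number of choices
for $a_i$ is at most
\[
 1+C\sqrt{\frac{y_iv}n}\,\max\Big\{1,\frac1{\rho\sqrt v}\Big\}\le Cy_iR.
\]
As $\prod_iy_i\le17^n$, there are at most $C^nR^{n-|E|}$ choices for $\ba'=(a_i)_{i\notin E}$.

By stability, $\rho(\ba')\le4\rho$. So Lemma~\ref{lem:ext}(a), with $g=f_{\ba'}$, leaves at most
\[
 p^3(6/\rho)^{|E|}\le p^3(6\sqrt n\,R)^{|E|}\le C^nR^{|E|}
\]
choices for the coordinates in $E$. Multiplying these bounds completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

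\noindent\emph{The lower bounds.}
We have $L\le n$, and each of the $p^L$ vectors supported on the first $L$ coordinates satisfies
$\rho(\ba)\ge2^{-L}\ge\rho$. Next let $H=\lfloor1/(10\rho\sqrt n)\rfloor$, so that $2H+1\le p$. Suppose that
$H\ge1$ and $\ba\in\{-H,\dots,H\}^n$. By Chebyshev's inequality, $|X\cdot\ba|\le2H\sqrt n$ with probability
at least $3/4$, and so $\rho(\ba)\ge3/(20H\sqrt n)\ge\rho$. Hence
\[
 N_{n,p}(\rho)\ge(2H+1)^n\ge(10\rho\sqrt n)^{-n}.
\]
When $H=0$, the zero vector gives the same inequality.

\medskip\noindent\emph{The upper bound in (i).}
We may assume that $n$ is large, because $N_{n,p}(\rho)\le2^{n^2}$. Start with a vector $\ba$ satisfying
$\rho(\ba)\ge\rho$. As long as the current vector is not stable, delete at most $n^{2/3}$ coordinates so that
its concentration more than doubles. Stop on reaching a stable vector, or after $\lceil\log^2n\rceil$ rounds.

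Let $\ba'$ be the final vector, let $m\le n^{3/4}$ be the number of deleted coordinates, and let
$d\in\{0,\dots,L\}$ satisfy $2^d\rho\le\rho(\ba')<2^{d+1}\rho$. Fix $d$ and the set of deleted positions, in
at most $(n+1)2^n$ ways. By Lemma~\ref{lem:ext}(a), each $\ba'$ arises from at most $(6/\rho)^mp^{d+2}$
vectors $\ba$. Since $p\le2^{n-m-\eps n/2}$, Lemma~\ref{lem:rough} and Proposition~\ref{prop:stable} apply in
dimension $n-m$, with $\eps/2$ in place of $\eps$.

If $\ba'$ is not stable, then $d\ge\log^2n$. By Lemma~\ref{lem:rough}, the number of such $\ba$ is at most
\[
 \Big(\frac n{2^d\rho}\Big)^{n-m}\Big(\frac6\rho\Big)^mp^{d+2}
 \le n^{2n}\rho^{-n}2^{-\eps dn/2}\le(\rho\sqrt n)^{-n}.
\]
By Proposition~\ref{prop:stable}, the number of $\ba$ for which $\ba'$ is stable is at most
\[
 C^n\Big(1+\frac1{2^d\rho\sqrt n}\Big)^{n-m}\rho^{-m}p^d
 \le(4C)^n\big(p^L\rho^{-m}+(\rho\sqrt n)^{-n}\big).
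\]
Here we used $p\le2^{n-m}$ and $n^{m/2}\le2^n$. If $\rho\ge2^{-n^{1/4}}$, then $\rho^{-m}\le2^n$. Otherwise,
\[
 p^L\rho^{-m}\le\rho^{-(1-\eps)n-m}\le\rho^{-(1-\eps/2)n}\le(\rho\sqrt n)^{-n}.
\]
In both cases we obtain the bound in (i).

\medskip\noindent\emph{The upper bound in (ii).}
Let $n_1=\lceil(\log p)/(1-\eps)\rceil$, so that $n\le n_1\le(1+2\eps)\log p$ for large $n$. Appending zeros
to a vector does not change its concentration. So part (i), in dimension $n_1$, gives
\[
 N_{n,p}(\rho)\le N_{n_1,p}(\rho)\le2C^{n_1}2^{(L+1)n_1}\le p^{(1+2\eps)L+C_1}
\]
for some $C_1=C_1(\eps)$. This suffices if $L\ge C_1/\eps$. If $L=0$, then $\rho>1/2$ and only the zero
vector is counted.

Finally, suppose that $1\le L<C_1/\eps$. By Lemma~\ref{lem:bases} with $j=1$, a vector with
$\rho(\ba)\ge\rho\ge2/p$ has $s\le4/\rho^2=O(1)$ nonzero coordinates. Fix its support, and fix the set
$A\subseteq\{\pm1\}^s$ of sign patterns that yield its most likely value. There are $n^{O(1)}$ ways to do so.
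Since $|A|\ge\rho2^s$, Odlyzko's observation shows that the span of $A-A$ has codimension at most $L$ in
$\F_p^s$. The restriction of $\ba$ to its support is orthogonal to this span, which leaves at most $p^L$
choices. Therefore $N_{n,p}(\rho)\le n^{O(1)}p^L\le p^{(1+3\eps)L}$ for large $n$.\qed

\end{document}
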